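# Inseparability, Hardness, and Measure of Disjoint NP Pairs Relative to a Random Oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how hard disjoint NP pairs are relative to a random oracle. Our main theorem says that, with probability 1, some language in $\mathrm{NP}\cap\mathrm{coNP}$ requires circuits of size $2^{\Omega(\sqrt n)}$ at every sufficiently large length, even if the circuits are quantum and receive quantum advice. The theorem is unconditional. We also prove that, with probability 1, no disjoint NP pair is NP-hard, even under nonuniform reductions of size $2^{\varepsilon n}$. Finally, we prove the conjecture of Fortnow, Lutz, and Mayordomo that, relative to some oracle, the disjoint NP pairs have measure 0 although NP does not.

## 1. Introduction

Many computational problems come with short certificates for both of their possible answers. The general form of such a problem is a *disjoint NP pair*, that is, a pair $(A,B)$ of disjoint languages in NP. To solve it is to decide some *separator*, a set that contains $A$ and avoids $B$. These pairs arose in the study of public-key cryptography [9, 14] and later became central to propositional proof complexity [22]. The pair is *complementary* if every string lies in $A\cup B$. It then has only one separator, and that separator is a language in $\mathrm{NP}\cap\mathrm{coNP}$.

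Fortnow, Lutz, and Mayordomo [11] showed that randomness alone produces hard pairs. If NP does not have measure 0 in EXP, then some disjoint NP pair has no separator in $\mathrm{TIME}(2^{n^k})$, for any given $k$. Their hypothesis holds relative to a random oracle [18]. Their pairs are far from complementary, however, since almost every string lies in neither set. The usual candidates for hard complementary pairs, such as factoring, depend on algebraic structure.

Our interest is in whether that structure is needed. Bennett and Gill [3] separated P from $\mathrm{NP}\cap\mathrm{coNP}$ relative to a random *permutation* and asked about a random oracle. Bennett, Bernstein, Brassard, and Vazirani [2] obtained an exponential quantum lower bound, again for a random permutation. Tardos [24] conjectured that the query-complexity analogues of P and $\mathrm{NP}\cap\mathrm{coNP}$ coincide relative to a random oracle. The work of Kahn, Saks, and Smyth [17] and of Smyth [23] confirms this in an average-case sense. In the other direction, Ghosal, Ishai, Korb, Kushilevitz, Lou, and Sahai [12] proved the random oracle separation under the assumption $\mathrm{UP}\not\subseteq\mathrm{RP}$. There the hardness comes from the assumption, and the oracle serves to remove a promise. Hitchcock, Sekoni, and Shafei [15] give a recent account of the problem and further conditional results.

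Our main theorem gives an unconditional exponential lower bound against nonuniform computation. With probability 1 over the oracle $R$, some language in $\mathrm{NP}^R\cap\mathrm{coNP}^R$ requires oracle circuits of size $2^{\Omega(\sqrt n)}$ at all but finitely many lengths. The circuits may be quantum and may receive an arbitrary quantum state that depends on $R$. In particular,
$$\mathrm{NP}^R\cap\mathrm{coNP}^R\not\subseteq \mathrm{BQP}^R/\mathrm{qpoly}.$$
The circuits may also use any fixed additional oracle, so even the nonuniform worst-case form of Tardos's conjecture is false. We know of no earlier unconditional superpolynomial circuit lower bound for this class relative to a random oracle.

As in [12], each input carries evidence that it satisfies a promise. Our evidence is a list of NP witnesses whose force is purely statistical. An expander graph makes hard inputs with such evidence exponentially more likely to occur than failures of the promise. We can therefore arrange for exponentially many independent hard inputs and no failures.

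We also prove two limits on the hardness of disjoint NP pairs relative to a random oracle. The first concerns the conjecture of Even, Selman, and Yacobi [9] that no disjoint NP pair is NP-hard. This conjecture holds relative to specially constructed oracles [13]. Its three standard consequences, including $\mathrm{NP}\ne\mathrm{coNP}$ and $\mathrm{NP}\neq\mathrm{UP}$, hold relative to a random oracle [3, 1, 19]. We show that the conjecture itself does, even for nonuniform pairs and reductions of exponential size. The second limit is the conjecture that closes [11]. We show that, relative to the join of a random oracle and a PSPACE-complete set, the disjoint NP pairs have measure 0.

## 2. Preliminaries

Logarithms are base 2. A *random oracle* $R\subseteq\{0,1\}^*$ contains each string independently with probability $\frac12$. We identify $R$ with its characteristic sequence.

A *pool* is a finite list of disjoint blocks of bits of $R$, all of the same length. A block is a *witness* if all its bits are 1. A pool is *empty* if it contains no witness. The pools below occupy pairwise disjoint bits, at addresses computable in polynomial time.

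The *size* of a circuit is its number of bits or qubits plus the total arity of its gates, including oracle gates. Quantum circuits use a fixed finite universal gate set that includes the NOT and Toffoli gates. A *quantum circuit with advice* has, besides its input and work qubits, a register that starts in an arbitrary state. It *decides* a language at length $n$ if it answers correctly with probability at least $\frac23$ on every input of length $n$. Both the circuit and the state may depend on the oracle.

We use the following standard facts. The first comes from taking the bipartite double cover of a fixed power of the Margulis–Gabber–Galil graph and applying the expander mixing lemma [16].

**Lemma 2.1.** *There is a constant $D\ge 96$ with the following property. For every perfect square $d$, one can construct in time $d^{O(1)}$ a $D$-regular bipartite multigraph with sides $V_0,V_1$ of size $d$ in which the number of edges between any $S_0\subseteq V_0$ and $S_1\subseteq V_1$ satisfies*
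$$e(S_0,S_1)\ \ge\ \frac{D|S_0||S_1|}{d}-\frac{Dd}{16}.$$

The second is the hybrid argument of [2].

**Lemma 2.2.** *Suppose that a quantum algorithm, started in a fixed and possibly mixed state, makes at most $T$ queries. Let $O$ be an oracle, and let $O'$ be drawn from a distribution under which each individual bit differs from that of $O$ with probability at most $\delta$. Then the expected absolute difference between the acceptance probabilities with $O$ and with $O'$ is at most $2T\sqrt\delta$.*

*Proof.* Purify the starting state. Let $\psi_j$ be the state before the $j$th query when the oracle is $O$, and let $\Pi$ project onto the queries at which $O$ and $O'$ differ. Replacing the queries one at a time shows that the two final states are at distance at most $2\sum_j\|\Pi\psi_j\|$. This distance bounds the difference in acceptance probabilities, and $\mathrm E\|\Pi\psi_j\|\le(\mathrm E\|\Pi\psi_j\|^2)^{1/2}\le\sqrt\delta$. ∎

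The third follows from basic inequalities of quantum information theory [25].

**Lemma 2.3.** *Let $Y_1,\dots,Y_k,W$ be independent finite random variables, and let $\alpha$ be a register of at most $a$ qubits whose state depends on them. On average over $i$, the joint state of $(Y_i,W,\alpha)$ is within trace distance $\sqrt{a/k}$ of the product of the state of $Y_i$ and the state of $(W,\alpha)$.*

*Proof.* By independence, the chain rule, and Holevo's bound,
$$\sum_i I(Y_i:W\alpha)\le I(Y_1\cdots Y_k:W\alpha)=I(Y_1\cdots Y_k:\alpha\mid W)\le a .$$
By the quantum Pinsker inequality, the $i$th distance is at most $\sqrt{I(Y_i:W\alpha)}$. Concavity of the square root finishes the proof. ∎

## 3. Inseparable Complementary NP Pairs

In this section we prove the main theorem. We first explain the idea informally.

Consider a group of $m$ pools, arranged in pairs. Each pool is empty with probability $q$, and we write $\theta=q/(1-q)$. Let an input name one pair and list a witness for every pool outside that pair. Put the input in $A$ if the first pool of the pair is nonempty, and in $B$ if the second is. Exactly one of these conditions holds, unless the group has no empty pool or its empty pools form a pair. Call either accident a fault. The probability of a fault is $(1-q)^m(1+m\theta^2/2)$. With probability $(1-q)^m m\theta$, on the other hand, exactly one pool is empty, and then the group has an input whose answer seems to require a search.

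The second probability can be larger than the first, but only by a factor of order $\sqrt m$. If we use so few groups that no fault occurs, we can expect hard inputs in only polynomially many groups. A small circuit could store their answers. To defeat circuits we need an exponential ratio.

We therefore let an input omit $d$ left pools and $d$ right pools, and we ask which side is at least half full. The hard case is that one side is entirely empty and the other is entirely full. A fault occurs if both sides are at least half full, or if neither is.

The omitted pools are selected by labeling the edges of an expander. Each vertex contributes one pool, named by the labels on its edges. The names of all the left pools determine the whole labeling, so the hard case can occur in very many ways. The names of half the left pools and half the right pools determine only about three quarters of the labeling. A configuration with that many empty pools on each side can therefore occur in exponentially fewer ways. For a suitable $\theta$, every faulty configuration suffers at least this disadvantage.

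The construction needs three constants besides the degree $D$ of Lemma 2.1. Fix a positive integer $\kappa$ with
$$2^{-D/2}<\frac1{e^\kappa-1}<4\cdot2^{-D/2}.$$
Such an integer exists because the permitted values of $e^\kappa$ form an interval whose endpoints have ratio greater than $e$. Let
$$\beta=-2^{D+1}\log(1-e^{-\kappa}),\qquad \nu=\lfloor\beta-3D/8\rfloor-2 .$$
Since $\beta\ge 2^{D+1}e^{-\kappa}\ge2^{D/2}$, the integer $\nu$ is positive.

**Construction 3.1.**

1. Let $d$ be a perfect square. Let $E$ be the edge set of the graph of Lemma 2.1, and let $E(v)$ be the set of edges at a vertex $v$. *Level $d$* of the oracle consists of $2^{\nu d}$ *groups*. Each group has $m=2^{D+1}d$ pools, one for each pair $(v,a)$ with $v\in V_0\cup V_1$ and $a\in\{0,1\}^{E(v)}$. Each pool has $\kappa2^d$ blocks of $d$ bits.

2. For each labeling $r\in\{0,1\}^E$, let
$$U_b(r)=\{(v,r|_{E(v)})\mid v\in V_b\}\quad(b=0,1),\qquad U(r)=U_0(r)\cup U_1(r).$$

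3. An *instance at level $d$* consists of a group $g$, a labeling $r$, and the index of one block in each pool of $g$ outside $U(r)$. It is *valid* if all these blocks are witnesses. Fix a constant $c$ such that instances at level $d$ can be encoded in $cd^2$ bits.

4. For $n\ge c$, let $d(n)$ be the largest perfect square with $c\,d(n)^2\le n$. A string $x$ of length $n$ is *valid* if its first $c\,d(n)^2$ bits encode a valid instance at level $d(n)$. Strings shorter than $c$ are invalid. With $g$ and $r$ denoting the group and labeling in $x$, define
$$\begin{aligned}
A(R)&=\{x\mid x\text{ is valid and at least }d(|x|)/2\text{ pools of }g\text{ in }U_0(r)\text{ are nonempty}\},\\
B(R)&=\{x\mid x\text{ is invalid or at least }d(|x|)/2\text{ pools of }g\text{ in }U_1(r)\text{ are nonempty}\}.
\end{aligned}$$

Note that $d(n)\ge\frac14\sqrt{n/c}$.

For a given group, let $Z$ be its set of empty pools, and let $Z_b$ consist of the members of $Z$ whose vertex is in $V_b$. Call $Z$ *consistent* if $Z\subseteq U(r)$ for some $r$.

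- The group is *faulty* if $Z$ is consistent and the numbers $|Z_0|,|Z_1|$ are both at most $d/2$ or both greater than $d/2$.
- The group is *critical* if $Z=U_b(r)$ for some $b$ and $r$. In this case $Z$ determines $b$ and $r$, because every edge meets $V_b$.

**Observation 3.2.**

1. *$A(R),B(R)\in\mathrm{NP}^R$.*
2. *If only finitely many groups are faulty, then $A(R)\in\mathrm{NP}^R\cap\mathrm{coNP}^R$.*

*Proof.* Validity is decidable in polynomial time, and nonemptiness of a pool is certified by a witness. This gives part 1.

An invalid string lies in $B(R)$ only. If $x$ is valid, with level $d$ and labeling $r$, then its group satisfies $Z\subseteq U(r)$. Hence $x\in A(R)$ iff $|Z_0|\le d/2$, and $x\in B(R)$ iff $|Z_1|\le d/2$. Unless the group is faulty, exactly one of these holds. Each level serves finitely many lengths. Under the hypothesis of part 2, the complement of $A(R)$ thus differs only finitely from $B(R)$. ∎

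The main theorem rests on two lemmas. The first counts faulty and critical groups.

**Lemma 3.3.** *With probability 1, every sufficiently high level $d$ has no faulty group and at least $2^{2d}$ critical groups.*

*Proof.* The pools of level $d$ are independently empty with probability $q=(1-2^{-d})^{\kappa2^d}$, which tends to $e^{-\kappa}$. Put $\theta=q/(1-q)$, and define $\beta_d$ by $(1-q)^m=2^{-\beta_dd}$. For all large $d$,
$$q\le\tfrac12,\qquad 2^{-D/2}\le\theta\le4\cdot2^{-D/2},\qquad|\beta_d-\beta|\le1. \tag{3.1}$$
A given set of $j$ pools is exactly the set $Z$ with probability $2^{-\beta_dd}\theta^j$.

Fix $S_0\subseteq V_0$ and $S_1\subseteq V_1$, of sizes $\sigma d$ and $\tau d$. A consistent set has at most one pool at each vertex. The consistent sets whose vertices are exactly $S_0\cup S_1$ correspond to the labelings of the edges that meet $S_0\cup S_1$. By Lemma 2.1, the number of these edges is
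$$Dd(\sigma+\tau)-e(S_0,S_1)\le Dd\left(\sigma+\tau-\sigma\tau+\tfrac1{16}\right).$$
By (3.1), $\theta^{(\sigma+\tau)d}\le 2^{4d}\,2^{-Dd(\sigma+\tau)/2}$. The probability that $Z$ is consistent and has vertex set $S_0\cup S_1$ is therefore at most
$$2^{-\beta_dd}\cdot2^{4d}\cdot2^{Dd\left(\frac{\sigma+\tau}2-\sigma\tau+\frac1{16}\right)} .$$
Now
$$\frac{\sigma+\tau}2-\sigma\tau=\frac14-\Big(\sigma-\frac12\Big)\Big(\tau-\frac12\Big),$$
and this is at most $\frac14$ when $\sigma,\tau$ are both at most $\frac12$ or both greater than $\frac12$. There are $2^{2d}$ choices of $(S_0,S_1)$, and $6\le D/16$. So a group is faulty with probability at most
$$2^{-\beta_dd}\cdot 2^{6d}\cdot2^{5Dd/16}\le2^{(3D/8-\beta_d)d}.$$
By the choice of $\nu$, level $d$ has a faulty group with probability at most $2^{(\nu+3D/8-\beta_d)d}\le2^{-d}$.

There are $2\cdot2^{Dd}$ sets $U_b(r)$, each of size $d$. So a group is critical with probability at least $2^{-\beta_dd}2^{Dd}\theta^d\ge2^{(D/2-\beta_d)d}$. The number of critical groups is binomially distributed with mean at least
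$$2^{(\nu+D/2-\beta_d)d}\ge2^{(D/8-4)d}\ge2^{8d}.$$
By Chebyshev's inequality, this number is less than $2^{2d}$ with probability at most $2^{-d}$. The Borel–Cantelli lemma completes the proof. ∎

Suppose that level $d=d(n)$ has at least $t=2^{2d}$ critical groups. For $1\le i\le t$, let $U_{b_i}(r_i)$ be the set of empty pools of the $i$th critical group. Let $x_i$ be the $n$-bit string that encodes this group, the labeling $r_i$, and the first witness in each pool outside $U(r_i)$, padded with zeros. Then
$$x_i\in A(R)\iff b_i=1. \tag{3.2}$$
The *success rate* of a circuit is the probability that it outputs $b_i$ on input $x_i$, for a uniformly random $i$.

The second lemma shows that no small circuit has a good success rate. Its proof adapts a familiar idea from lower bounds against advice [20, 8]: short advice says little about a typical one of many independent problems.

**Lemma 3.4.** *Fix an oracle $K$. Let $n$ be sufficiently large, and let $d=d(n)$. Let $\mathcal E_n$ be the event that level $d$ has at least $2^{2d}$ critical groups and some quantum circuit with advice, of size at most $2^{d/5}$ and with oracles $R$ and $K$, has success rate at least $\frac12+2^{-d/8}$. Then $\Pr[\mathcal E_n]\le6\cdot2^{-d/8}$.*

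*Proof.* Only finitely many bits of $R$ are relevant. Condition on the set of critical groups at level $d$, which we may assume has at least $t=2^{2d}$ members. Condition also on $r_1,\dots,r_t$, and on all bits of $R$ except those in the pools $U(r_i)$ of the $i$th critical group, for $1\le i\le t$. This fixes $x_1,\dots,x_t$. It suffices to prove the bound under each such conditioning.

Let $Y_i$ be the contents of the $2d$ unfixed pools of the $i$th critical group. Different groups use different bits, so $Y_1,\dots,Y_t$ are independent. The bit $b_i$ is a function of $Y_i$, and it is uniform because $|U_0(r_i)|=|U_1(r_i)|$. Given $b_i$, the pools of $Y_i$ are independent. Those on side $b_i$ are conditioned to be empty, and the others are conditioned to be nonempty.

For each value of $Y=(Y_1,\dots,Y_t)$, select a circuit with advice. If $\mathcal E_n$ holds, select one as in the definition of $\mathcal E_n$. Otherwise, select the constant circuit that outputs a majority value of $b_1,\dots,b_t$. The expected success rate $p$ of the selected circuit satisfies
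$$p\ge\tfrac12+2^{-d/8}\Pr[\mathcal E_n]. \tag{3.3}$$
Let $\alpha$ be a register holding the description of this circuit and its advice state. For large $d$, the register has at most $a=2^{d/4}$ qubits, and the circuit makes at most $T=2^{d/4}$ queries to $R$.

Thus $p$ is the probability of success in the following experiment: choose $Y$ and $i$, read the description in $\alpha$, run that circuit on $x_i$, and compare its output with $b_i$. We change the experiment three times.

*First change.* Let $k=2^d$. Choose $i$ by taking a uniformly random $k$-element set $I\subseteq\{1,\dots,t\}$ and then a uniformly random element of $I$. Before running the circuit, replace $Y_j$ in the oracle by zeros for every $j\in I-\{i\}$. Given $Y$ and $i$, each oracle bit is altered with probability at most $k/t=2^{-d}$. By Lemma 2.2, the probability of success changes by at most $2T2^{-d/2}=2\cdot2^{-d/4}$.

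*Second change.* Fix $I$, and let $W=(Y_j)_{j\notin I}$. For each $i\in I$, the experiment now uses only $(Y_i,W,\alpha)$. Replace $Y_i$, and with it $b_i$, by a fresh copy that is independent of $(W,\alpha)$. By Lemma 2.3, the probability of success changes by at most $\sqrt{a/k}\le2^{-d/4}$ on average over $i\in I$.

*Third change.* The fresh copy of $Y_i$ can be generated as follows.

1. Choose $Y^0$ by filling every block of all $2d$ pools with an independent, uniformly random string other than $1^d$.
2. Independently choose $b_i$. For each pool on side $1-b_i$, select a set of blocks by including each block with probability $2^{-d}$ and conditioning on the set being nonempty.
3. Overwrite the selected blocks of $Y^0$ with $1^d$.

Given $Y^0$ and $b_i$, each bit is altered with probability at most $2^{-d}/(1-q)\le2^{1-d}$, by (3.1). Now run the circuit with $Y^0$ in place of $Y_i$. By Lemma 2.2, applied for each value of $Y^0$, $b_i$, $W$, and the circuit description, the probability of success changes by at most $2T2^{(1-d)/2}\le3\cdot2^{-d/4}$.

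In the final experiment the output is independent of the uniform bit $b_i$, so the probability of success is $\frac12$. Hence $p\le\frac12+6\cdot2^{-d/4}$, and the lemma follows from (3.3). ∎

**Theorem 3.5 (main theorem).** *There is a constant $\varepsilon>0$ such that, for every oracle $K$, the following hold with probability 1 over $R$.*

1. *$A(R)\in\mathrm{NP}^R\cap\mathrm{coNP}^R$.*
2. *For every sufficiently large $n$, no quantum circuit with advice, of size at most $2^{\varepsilon\sqrt n}$ and with oracles $R$ and $K$, decides $A(R)$ at length $n$. In fact, there is a nonempty set $X_n\subseteq\{0,1\}^n$ such that every such circuit is correct on a random element of $X_n$ with probability less than $\frac12+2^{-\varepsilon\sqrt n}$.*

*Proof.* Part 1 follows from Lemma 3.3 and Observation 3.2.

Let $\varepsilon=1/(32\sqrt c)$, so that $\varepsilon\sqrt n\le d(n)/8$. By Lemma 3.4, $\sum_n\Pr[\mathcal E_n]$ converges. With probability 1, therefore, only finitely many of the events $\mathcal E_n$ occur. By Lemma 3.3, with probability 1 the set $X_n=\{x_1,\dots,x_t\}$ is defined for all large $n$. Part 2 now follows from (3.2). ∎

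## 4. NP-Hardness of Disjoint NP Pairs

We next show that, hard as they are, disjoint NP pairs do not capture the difficulty of NP relative to a random oracle. A pair is *$\mathrm{NP}^R$-hard* if $\mathrm{NP}^R\subseteq\mathrm P^{R\oplus S}$ for every separator $S$ of the pair.

We use two published results.

- **The dual BKR inequality** [17]. Let $X,Y\subseteq\{0,1\}^N$. Let $X\diamond Y$ be the set of pairs $(u,u')$ for which there are disjoint sets $I,J$ of coordinates such that every point agreeing with $u$ on $I$ is in $X$, and every point agreeing with $u'$ on $J$ is in $Y$. For independent uniform $u,u'$,
$$\Pr[(u,u')\in X\diamond Y]\le\Pr[u\in X\cap Y].$$
- **Boppana's theorem** [4]. If $F$ is computed by an AND/OR/NOT circuit of unbounded fan-in, fixed depth $h$, and size $M$, then, for uniform $z$,
$$\sum_j\Pr[F(z)\ne F(z\oplus e_j)]=O((\log M)^{h-1}).$$

The next lemma is a form of the average-case prediction argument of [17, 23]. We include a proof because we need it for formulas that may both be false, and because Section 5 uses the tree itself.

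**Lemma 4.1.** *Let $f$ and $g$ be DNF formulas of width at most $w$, where $w\ge1$, in independent uniformly random bits. Let $0<\delta<1$. There is a decision tree of depth at most $Q=\lceil3w^2/\delta^2\rceil$ that names one of $f$ and $g$, such that the named formula is true with probability at most*
$$\sqrt{\Pr[f\wedge g]+\delta}+2\delta .$$

*Proof.* Let $\eta=\delta/w$. For an assignment $u$, let $I(u)$ be the set of variables in the first term of $f$ that $u$ satisfies, or $\emptyset$ if there is no such term. Define $J(u)$ from $g$ in the same way.

At a node with partial assignment $\rho$, the tree uses estimates of $\Pr[f\mid\rho]$, of $\Pr[g\mid\rho]$, and of $\Pr[v\in I(u)\mid\rho]$ for each unread variable $v$. Any estimates with error at most $\eta/3$ will do. If fewer than $Q$ variables have been read and some unread variable has estimate at least $2\eta/3$, the tree reads the first such variable. Otherwise it stops and names the formula with the smaller estimate.

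Each variable that the tree reads belongs to $I(u)$ with conditional probability at least $\eta/3$, and $|I(u)|\le w$. The expected number of variables read is therefore at most $3w/\eta$. By Markov's inequality, the tree reads $Q$ variables with probability at most $\delta$.

At any leaf $\rho$ of depth less than $Q$, every unread $v$ has $\Pr[v\in I(u)\mid\rho]<\eta$. Let $u,u'$ be independent random extensions of $\rho$. The sets $I(u)$ and $J(u')$ share an unread variable with probability at most $w\eta=\delta$. The dual BKR inequality, applied to the unread variables, gives
$$\Pr[f\mid\rho]\,\Pr[g\mid\rho]\le\Pr[f\wedge g\mid\rho]+\delta .$$
So the named formula is true with conditional probability at most $\sqrt{\Pr[f\wedge g\mid\rho]+\delta}+2\eta/3$. Average over the leaves and use concavity of the square root. ∎

For each string $x$, let $P_x$ be a pool of $2^{|x|}$ blocks of $|x|$ bits. Let
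$$L(R)=\{x\mid P_x\text{ is nonempty}\}.$$
This language is in $\mathrm{NP}^R$.

**Definition 4.2.** A *pair reduction of size $s$ for length $n$* consists of three oracle circuits, each of size at most $s$. Two of them, $C_1$ and $C_{-1}$, are nondeterministic and have the same input length. The third, $C$, is deterministic and has $n$ inputs. Besides gates for $R$, it has gates that query a set $S$ of inputs of $C_1$.

The reduction is *correct for $R$* if $C_1^R$ and $C_{-1}^R$ accept disjoint sets and, for every separator $S$ of these sets, $C^{R,S}$ decides $L(R)$ at length $n$.

**Theorem 4.3.** *There is a constant $\varepsilon>0$ such that, with probability 1 over $R$, for every sufficiently large $n$, no pair reduction of size $2^{\varepsilon n}$ for length $n$ is correct for $R$.*

*Proof.* Let $s=\lfloor2^{\varepsilon n}\rfloor$, where $\varepsilon$ is sufficiently small and $n$ is sufficiently large. In particular, $s\ge n$. Let $\delta=(100s)^{-2}$. The constants implicit in $O(\cdot)$ below do not depend on $\varepsilon$. On a fixed input, acceptance by $C_1$ or $C_{-1}$ is a DNF in the bits of $R$ with width at most $s$ and at most $2^{O(s)}$ terms.

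*Claim.* Fix a pair reduction, a string $x$ of length $n$, and all bits of $R$ outside $P_x$. Then the reduction is correct with probability at most $1-\delta$ over $P_x$.

Suppose not. We build a decision tree on the bits of $P_x$ by simulating $C$ on $x$. Queries to $R$ are answered truthfully, and a repeated query to $S$ receives its earlier answer. For a new query $y$ to $S$, let $f$ and $g$ express that $C_1$ and $C_{-1}$ accept $y$, restricted by all the bits fixed or read so far. Run the tree of Lemma 4.1. Answer 0 if it names $f$, and answer 1 if it names $g$. Call the answer *wrong* if the named formula is true.

The event $f\wedge g$ implies that the reduction is incorrect. Its conditional probability, averaged over the earlier part of the simulation, is thus at most $\delta$. By Lemma 4.1 and concavity, each of the at most $s$ answers is wrong with probability at most $\sqrt{2\delta}+2\delta\le1/(50s)$. If the reduction is correct and no answer is wrong, then the answers agree with some separator, and the simulation decides whether $x\in L(R)$. Hence a decision tree of depth $O(s^7)$ decides whether $P_x$ is empty with probability at least $0.9$.

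For small $\varepsilon$, however, this tree touches only $o(2^n)$ blocks. It touches a witness with probability $o(1)$. Whatever the touched blocks contain, the remaining blocks contain no witness with probability $1/e+o(1)$. The tree is therefore correct with probability at most $1-1/e+o(1)<0.9$. This contradiction proves the claim.

Encode the pair reductions by nonzero strings of a common length $O(s^2)$. Let $F(R)$ be the code of the first reduction that is correct for $R$, or the all-zero string if there is none.

A reduction is incorrect exactly when either $C_1$ and $C_{-1}$ accept a common input, or there are an input $x$ and a list of answers for the oracle gates of $C$ such that

- the answers to queries to $R$ are truthful, and equal queries to $S$ have equal answers;
- no query to $S$ with answer 1 is accepted by $C_{-1}$, and no query to $S$ with answer 0 is accepted by $C_1$; and
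- the output of $C$ disagrees with $L(R)$ on $x$.

This condition is a constant-depth circuit of size $2^{s^{O(1)}}$ in the bits of $R$. The same is then true of each bit of $F$.

Let $R^x$ be $R$ with the pool $P_x$ resampled. To compare $F(R)$ with $F(R^x)$, choose two independent copies of each $P_x$ with $|x|=n$, and one copy of all other bits. Let $z\in\{0,1\}^{2^n}$ select one copy of each pool. For uniform $z$, the oracles selected by $z$ and $z\oplus e_x$ are jointly distributed as $R$ and $R^x$. Once the copies are fixed, each bit of $F$ is a constant-depth circuit of size $2^{s^{O(1)}}$ in $z$. Boppana's theorem, summed over the bits of $F$, gives
$$\sum_{|x|=n}\Pr[F(R)\ne F(R^x)]\le s^{O(1)}.$$
Fix an $x$ whose term in this sum is at most $s^{O(1)}2^{-n}$.

Given the bits outside $P_x$, the values $F(R)$ and $F(R^x)$ are independent and identically distributed. By the claim, each nonzero value has conditional probability at most $1-\delta$. Therefore
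$$\delta\cdot\Pr[F(R)\text{ is nonzero}]\le\Pr[F(R)\ne F(R^x)]\le s^{O(1)}2^{-n}.$$
For small $\varepsilon$, it follows that some reduction is correct with probability at most $2^{-n/2}$. The Borel–Cantelli lemma completes the proof. ∎

**Corollary 4.4.** *The conjecture of Even, Selman, and Yacobi holds relative to a random oracle. That is, with probability 1, no disjoint $\mathrm{NP}^R$ pair is $\mathrm{NP}^R$-hard.*

*Proof.* Suppose that $(A,B)$ is an $\mathrm{NP}^R$-hard disjoint $\mathrm{NP}^R$ pair. Then a single machine reduces $L(R)$ to all its separators. This fact is due to Grollmann and Selman [14], and it has the following short proof.

The separators form a nonempty closed subset of Cantor space. For each clocked polynomial-time machine, the separators with which it decides $L(R)$ form a closed set, and these countably many sets cover all separators. By the Baire category theorem, one machine works for all separators that extend some finite initial segment of a separator. Answering the queries in this segment from a table gives a machine that works for every separator.

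Convert this machine and the machines for $A$ and $B$ into circuits, encoding the queries to the separator as strings of one length. This gives correct pair reductions of polynomial size for all lengths. By Theorem 4.3, such reductions exist with probability 0. ∎

## 5. The Measure of Disjoint NP Pairs

We recall the definitions of [11]. A disjoint pair $(A,B)$ is coded as a sequence over $\{-1,0,1\}$, indexed by the strings in their standard order. The symbol at a string is 1 if the string is in $A$, $-1$ if it is in $B$, and 0 otherwise. A *pair martingale* is a function $M:\{-1,0,1\}^*\to[0,\infty)$ with
$$M(u)=\tfrac14M(u0)+\tfrac38M(u1)+\tfrac38M(u(-1)).$$
It *succeeds* on a pair if it is unbounded on the prefixes of the pair's sequence. The class disjNP of disjoint NP pairs has measure 0 in disjEXP if one pair martingale, computable in time $2^{(\log|u|)^{O(1)}}$, succeeds on all its members. In the relativized statement the martingale may use the oracle.

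Fortnow, Lutz, and Mayordomo proved that $\mu(\mathrm{disjNP}\mid\mathrm{disjEXP})\ne0$ implies $\mu(\mathrm{NP}\mid\mathrm{EXP})\ne0$. They conjectured that the converse fails relative to some oracle, proposed the oracle used below, and suggested adapting the argument of [17]. We carry out their suggestion.

We need Braverman's theorem [5]: for each depth $h$ there is a constant $c_h$ such that every $(\log(N/\eta))^{c_h}$-wise independent distribution gives every circuit of depth $h$ and size $N$ an acceptance probability within $\eta$ of its uniform one. Replacing a random oracle by a short seed in this way goes back to Nisan and Wigderson [21].

**Theorem 5.1.** *Let $K$ be PSPACE-complete, and let $H=K\oplus R$. With probability 1 over $R$,*
$$\mu(\mathrm{NP}^H\mid\mathrm{EXP}^H)\ne0\qquad\text{and}\qquad\mu(\mathrm{disjNP}^H\mid\mathrm{disjEXP}^H)=0 .$$

*Proof.* The first statement is the theorem of Kautz and Miltersen [18], relativized to $K$, as noted in [11]. We prove the second.

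Fix two nondeterministic oracle machines with a common polynomial time bound $w=w(n)$. Let $G$ be the set of those $R$ for which they accept disjoint languages with oracle $K\oplus R$. The set $G$ is closed. Let $G_n$ be the set of oracles whose first $n$ bits agree with some member of $G$. The sets $G_n$ decrease to $G$, so $\Pr[G_n-G]\to0$.

Let $f_n$ and $g_n$ be the DNFs in the bits of $R$ that express acceptance of $0^n$ by the two machines. They have one term for each accepting path, in lexicographic order, and width at most $w$. For $n\ge2$, define a *predictor* as follows. It reads the first $n$ bits of $R$, restricts $f_n$ and $g_n$ accordingly, and runs the tree of Lemma 4.1 with $\delta=1/n$. It outputs 1 if the tree names $f_n$, and $-1$ otherwise. It *errs at $n$* if the named formula is true. For $R\in G$, this means that the output equals the symbol of the pair at $0^n$.

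The predictor can be run in polynomial time with oracle $H$. Indeed, each probability that the tree must estimate is the acceptance probability of a circuit of depth at most 3 and size $2^{n^{O(1)}}$. For example, a variable belongs to $I(u)$ iff some term containing it is true and all earlier terms are false. By Braverman's theorem, an $n^{O(1)}$-wise independent assignment to the unread bits gives the required accuracy. Such an assignment is obtained by taking one bit of each value of a random polynomial of degree $n^{O(1)}$ over the field with $2^{w+1}$ elements. For each such polynomial, the event can be evaluated in polynomial space, because $K\in\mathrm{PSPACE}$. The estimates, and hence the next move of the tree, can thus be computed in polynomial space from $0^n$ and the bits read so far. The oracle $K$ supplies this move in polynomial time, and the tree has polynomial depth.

Membership in $G_n$ depends only on the first $n$ bits of $R$, and $f_n\wedge g_n$ is false throughout $G$. Apply Lemma 4.1 for each value of these $n$ bits, and average using the Cauchy–Schwarz inequality. This gives
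$$\Pr[R\in G\text{ and the predictor errs at }n]\le\sqrt{\Pr[G_n-G]+1/n}+2/n\longrightarrow0 .$$
Let $e(N)$ be the number of $n\le N$ at which the predictor errs. The expectation of $\mathbf 1_G\cdot e(N)/N$ tends to 0. By Fatou's lemma,
$$\liminf_{N\to\infty}e(N)/N=0 \tag{5.1}$$
for almost every $R\in G$. There are only countably many pairs of machines. With probability 1, therefore, every disjoint $\mathrm{NP}^H$ pair has a predictor that runs in polynomial time with oracle $H$ and satisfies (5.1).

It remains to combine the predictors into one martingale. For $i\ge1$, let $M_i$ start with capital 1 and bet only on strings $0^n$ with $n\ge i$. It bets on $0^n$ if the $i$th deterministic oracle machine, with oracle $H$ and input $0^n$, outputs a symbol $b\in\{-1,1\}$ within $2^n$ steps. Its capital is then multiplied by $\frac12$ if the next symbol is $b$, and by $\frac{13}{10}$ otherwise. The bet is fair because
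$$\tfrac38\cdot\tfrac12+\tfrac58\cdot\tfrac{13}{10}=1.$$

Let $M=\sum_{i\ge1}2^{-i}M_i$. A bet on $0^n$ affects $M_i(u)$ only if $|u|\ge2^n$, and $M_i(u)=1$ for $i>|u|$. So $M(u)$ is exactly computable with oracle $H$ in time polynomial in $|u|$.

Suppose that the $i$th machine is a polynomial-time predictor satisfying (5.1) for a given pair. After the string $0^N$, the capital of $M_i$ is at least a positive constant times
$$\left(\tfrac12\right)^{e(N)}\left(\tfrac{13}{10}\right)^{N-e(N)},$$
which is unbounded. Hence $M$ succeeds on every disjoint $\mathrm{NP}^H$ pair. ∎

Theorem 3.5 applies with the same $K$. Relative to $H$, then, the disjoint NP pairs have measure 0, and yet some complementary pair is exponentially inseparable.

We do not know whether the exponent $\sqrt n$ in the main theorem is optimal. It arises because an input lists $\Theta(d)$ witnesses of $\Theta(d)$ bits each, while the hardness obtained is $2^{\Theta(d)}$. The contrast with search problems is also of interest. Total NP search problems, whose solutions need not be unique, can be hard on efficiently samplable distributions relative to a random oracle [6, 10]. Our hard inputs are exponentially rare. Finally, our pair is complementary with probability 1 and up to finitely many exceptions. This is why the theorem does not conflict with the black-box barrier of Bitansky, Degwekar, and Vaikuntanathan [7], which concerns constructions that are correct for every implementation of the underlying primitive.
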